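\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\begin{document}
\title{Provable reconstruction of point sets\\ from moments of bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the reconstruction of a finite multiset in $\R^d$ from its $k$-deck, the list of congruence classes of its subsets of at most $k$ points. We prove that there is a $k$, depending on $d$ alone, for which the $k$-deck determines every finite multiset up to a rigid motion. The number of points is arbitrary and no genericity is assumed. This settles a 2003 conjecture of Pebody, Radcliffe, and Scott, previously known for $d\le2$, as well as their conjectures for the hyperbolic plane and the M\"obius group. The proof selects moments that isolate a smaller group, aligns a torus by frequency marching, and backfills the remaining points. In dimension three, it follows that atom-centered correlations up to a fixed order distinguish all atomic environments, and that a fixed number of cryo-EM moments determines every atomic model with integer weights.
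\end{abstract}

\section{Introduction}

Problems in combinatorics, imaging, and materials modeling often require a configuration of points to be recovered from measurements that do not see its position or orientation. Let a group $G$ act on a set $X$, and call a finitely supported function $f:X\to\Z_{\ge0}$ a \emph{multiset}. The measurements in this paper are the \emph{moments}
\begin{align}
M_f(x_1,\dots,x_j):=\sum_{(y_1,\dots,y_j)\in G\cdot(x_1,\dots,x_j)}f(y_1)\cdots f(y_j),
\qquad 1\le j\le k,
\label{eq:moments}
\end{align}
which count the congruent copies of each $j$-tuple in $f$. The \emph{$k$-deck} of $f$ lists its submultisets of size at most $k$, each up to the action of $G$. It determines~\eqref{eq:moments}, since tuples can be counted according to the submultiset that they occupy. We ask whether one value of $k$ identifies the orbit of every $f$.

The combinatorial study of this question goes back to Alon, Caro, Krasikov, and Roditty~\cite{ACKR}, whose counting method gives a value of $k$ that is logarithmic in the number of points. Radcliffe and Scott showed that $k=3$ suffices on the line~\cite{RS99}. Pebody, Radcliffe, and Scott showed that $k=18$ suffices for rigid motions of the plane~\cite{PRS}. They conjectured that a finite $k$ exists in every Euclidean dimension, and also for the hyperbolic plane and for M\"obius transformations. Their proof approximates the circle by finite cyclic groups, and $\SO(3)$ has no such approximation.

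The three-dimensional case arose independently in atomistic machine learning, where the moments for $\OO(3)$ are the standard descriptors of the neighborhood of an atom. Order three is insufficient~\cite{Poz}, and Nigam et al.\ point out that completeness has not been proved at any higher order~\cite{Nigam}. Recently, Domina and Ceriotti exhibited indistinguishable pairs at higher orders, and at every order if the angular resolution is truncated~\cite{DC}.

\paragraph{Isolation and frequency marching.}
In outline, our proof resembles the recovery scheme of Balanov, Bendory, Edidin, Katz, Kreymer, and Sharon for cryo-EM~\cite{BBE}. A projected moment is a sum of many contributions. They place its arguments on \emph{isolating shells}, where support constraints remove the unwanted terms. They recover the isolated part by frequency marching, and then backfill the rest from moments in which only one argument is unknown.

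The moment~\eqref{eq:moments} is also a sum, with one term for each placement of the tuple. We reserve some of its arguments for an \emph{isolating tuple}, a bounded set of points that fits inside the support of $f$ only under motions from a proper subgroup. In~\cite{BBE}, isolating shells exist by assumption. Most of our work goes into proving that isolating tuples always exist.

\paragraph{Main results.}
Theorem~\ref{thm:main} gives a finite $k$ for free actions of any compact Lie group, for Euclidean, spherical, and hyperbolic space of any dimension, and for the M\"obius group. It proves all three conjectures of~\cite{PRS}. In particular, for $d\ge3$ it replaces the logarithmic bound by a constant. Points may carry labels, such as chemical species. Section~\ref{sec:consequences} derives the consequences for atomic environments and cryo-EM. We do not obtain a practical value of $k$.

\paragraph{Related work.}
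The abelian case is due to Gr\"unbaum and Moore~\cite{GM} for cyclic groups and to Pebody~\cite{Peb} for finite abelian groups. Section~\ref{sec:march} is a short version of their Galois-theoretic argument, with a weaker constant. Reductions from a group to a subgroup, like those of Section~\ref{sec:backfill}, appear in~\cite{PRS,RS06}.

Generic point sets are determined by their pairwise distances~\cite{BK}, and functions on a compact group with invertible Fourier coefficients are determined by their third moment~\cite{Kak}. Neither result covers all configurations. The complete invariants of~\cite{WK,Nigam} do cover all configurations, but they process all the points in each local frame before combining frames, so they are not moments of bounded order.

As a tool, we need a bound on convolution operators. Becker and Breuillard~\cite{BB} derive a uniform spectral gap from the height gap theorem~\cite{Bre}, and ask about bounds of the kind we need in their ``$1\%$ problem.'' To keep the paper self-contained, Appendix~\ref{app} proves the case used here.

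\section{Preliminaries}

\paragraph{Notation.}
We write $(gf)(x)=f(g^{-1}x)$. An \emph{abelian coset} is a coset of an abelian subgroup. The left regular representation of $G$, viewed as a discrete group, is denoted by $\lambda$, and $\lambda(\mu)=\sum_g\mu(g)\lambda(g)$. A projection of $\C^n$ is always orthogonal, and is \emph{nontrivial} if it is neither $0$ nor the identity. We use the fact that a smooth action of a compact Lie group on a compact manifold has finitely many conjugacy classes of stabilizers~\cite[Chapter~IV]{Bredon}.

\subsection{Placements and reconstruction order}

Given finite sets $T\subset S\subset X$, the \emph{placements} of $T$ are
\begin{align}
\Pl(T):=\{g\in G:\ gT\subset S\}.
\end{align}
The set $S$ will be clear from the context. Note that $1\in\Pl(T)$ and $\Pl(T\cup T')=\Pl(T)\cap\Pl(T')$. If a tuple has trivial stabilizer, then
\begin{align}
M_f(x_1,\dots,x_j)=\sum_{g\in G}f(gx_1)\cdots f(gx_j).
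\label{eq:free}
\end{align}
Define the \emph{reconstruction order} $\kappa(G)$ as the least $k\ge2$ such that, on every free $G$-set, multisets with equal moments up to order $k$ lie in the same orbit. If there is no such $k$, put $\kappa(G)=\infty$.

\subsection{Adjoint groups and large overlaps}

Let $G$ be a connected nonabelian compact Lie group. Its Lie algebra has a simple ideal $\mathfrak s$, of dimension $n\ge3$, and its action on $\mathfrak s$ defines a homomorphism $\pi:G\to\SO(n)$. We call $\pi(G)$ an \emph{adjoint group}. It is connected, has trivial center, and is irreducible on $\C^n$. By Burnside's theorem, it spans the $n\times n$ matrices.

\begin{lem}[Noncommuting conjugates]
\label{lem:noncommuting}
If $G\subset\SO(n)$ is an adjoint group and $p,p'$ are nontrivial projections, then $[gpg^{-1},p']\ne0$ for some $g\in G$.
\end{lem}

\begin{proof}
Otherwise the conjugates of $p$ generate a unital $*$-algebra, normalized by $G$, that is neither $\C$ nor $M_n(\C)$. Since $G$ is connected, it fixes the finitely many central projections of this algebra. By Schur's lemma the center is $\C$. Hence $\C^n=V\otimes V'$, with both dimensions at least two, and the algebra is $\operatorname{End}(V)\otimes1$.

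Derivations of $\operatorname{End}(V)$ are inner, so $\mathfrak s$ acts by a tensor product of two representations, both necessarily irreducible. Each of $\operatorname{End}(V)$ and $\operatorname{End}(V')$ then contains the trivial and the adjoint representation. Thus $M_n(\C)$ has two independent invariant elements, contradicting Schur's lemma.
\end{proof}

The following estimate is proved in Appendix~\ref{app}.

\begin{proposition}[Convolution bound]
\label{prop:spectral}
For every compact Lie group $G$ there are $C,\varepsilon>0$ with the following property. If $\mu\ge0$ is a finitely supported measure on $G$ of mass at most one, and every abelian coset has mass at most $\beta$, then $\|\lambda(\mu)\|\le C\beta^\varepsilon$.
\end{proposition}

\begin{lem}[Covering the large overlaps]
\label{lem:cover}
For every adjoint group $G$ there is an integer $c\ge1$ such that, for all finite nonempty $S\subset G$ and all $0<\alpha\le1/2$, the set $Y=\{g:|gS\cap S|\ge\alpha|S|\}$ is covered by at most $\alpha^{-c}$ abelian cosets.
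\end{lem}

\begin{proof}
Choose a maximal set $A\subset Y$ whose intersection with each abelian coset is linearly independent in $M_n(\C)$. Commuting unitary matrices are simultaneously diagonalizable, so these intersections have at most $n$ elements. For the uniform measure $\mu$ on $A$,
\[
\alpha\le|S|^{-1}\langle\lambda(\mu)1_S,1_S\rangle\le C(n/|A|)^\varepsilon .
\]
Thus $|A|\le n(C/\alpha)^{1/\varepsilon}$. By maximality, each element of $Y$ is in the span of a set $I\subset A$ that lies in an abelian coset. There are at most $(|A|+1)^n$ such sets. For $a\in I$, the matrices in $a^{-1}\operatorname{span}I$ commute, so $G\cap\operatorname{span}I$ lies in one abelian coset.
\end{proof}

\section{Main result}

\begin{thm}
\label{thm:main}
\textup{(a)} Every compact Lie group $G$ has $\kappa(G)<\infty$.

\textup{(b)} Consider any of the following actions:
\begin{enumerate}
\item[\textup{(i)}] the isometries, or the orientation-preserving isometries, of $\R^d$ or of hyperbolic space $\mathbb H^d$;
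\item[\textup{(ii)}] $\OO(d)$ or $\SO(d)$ on $\R^d$, and in particular on the unit sphere;
\item[\textup{(iii)}] $\mathrm{PGL}_2(\C)$ on the Riemann sphere.
\end{enumerate}
There is a $k$, depending only on the action, such that any two multisets with equal moments up to order $k$ lie in the same orbit. In particular, every multiset is determined up to the group by its $k$-deck. The same $k$ works if the points carry labels on which the group acts trivially.
\end{thm}

We first outline the recovery. We then establish its three stages, and combine them at the end of Section~\ref{sec:backfill}.

\subsection{The recovery scheme}

Suppose that all placements of $T$ lie in a subgroup $H$. Including $T$ among the arguments of~\eqref{eq:free} removes every term with $g\notin H$. Proposition~\ref{prop:isolate} provides such a $T$, of bounded size, whenever $G$ is connected and nonabelian. We therefore descend through subgroups of decreasing dimension until we reach a torus. There, Proposition~\ref{prop:march} aligns the Fourier phases. Proposition~\ref{prop:backfill} then climbs back, recovering at each level the part of the multiset that was left out.

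The first observation is that a single polynomial equation on the placements can be upgraded to a subgroup.

\begin{lem}[Reduction to a subgroup]
\label{lem:subgroup}
Let $G$ be a compact Lie group, and let $\mathcal P$ be a finite-dimensional space of continuous functions on $G$ that is invariant under left translation. Let $\emptyset\ne T\subset S\subset G$ be finite, and suppose that a nonzero element of $\mathcal P$ vanishes on $\Pl(T)$. Then there is a nonempty $T'\subset S$, with $|T'|\le|T|\dim\mathcal P$, whose placements lie in a proper closed subgroup. This subgroup belongs to one of finitely many conjugacy classes, which depend only on $G$ and $\mathcal P$.
\end{lem}

\begin{proof}
Let $I\ne0$ be the subspace of $\mathcal P$ that vanishes on $\Pl(T)$. Choose $Q\subset\Pl(T)$, with $1\in Q$ and $|Q|\le\dim\mathcal P$, so that $I$ is also the subspace that vanishes on $Q$. Put $T'=QT\subset S$.

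If $g\in\Pl(T')$, then $gQ\subset\Pl(T)$, so $\psi(g\,\cdot)\in I$ for every $\psi\in I$. Hence $\Pl(T')$ lies in the stabilizer of $I$. Since $1\in\Pl(T)$, every $\psi\in I$ vanishes on this stabilizer, which is therefore proper. The finiteness follows from the action of $G$ on the Grassmannians of $\mathcal P$.
\end{proof}

\subsection{Isolating tuples}

\begin{proposition}[Isolating tuples]
\label{prop:isolate}
Let $G$ be a connected nonabelian compact Lie group. There are an integer $k$ and proper closed subgroups $H_1,\dots,H_r$ with the following property. Every finite nonempty $S\subset G$ has a nonempty subset $T$, with $|T|\le k$, whose placements lie in a conjugate of some $H_i$.
\end{proposition}

We choose $T$ by sampling from several subsets of $S$. A motion with small overlap is unlikely to be a placement of a random tuple, but such motions can be too numerous for a union bound. By Lemma~\ref{lem:cover}, they then come in large abelian families. We show that two families that do not commute are responsible for almost disjoint parts of $S$, however different their sizes are.

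It suffices to treat an adjoint group $G\subset\SO(n)$. Indeed, a tuple for $\pi(S)$ lifts to $S$, and the placements of the lift lie in the preimage of the corresponding subgroup. Fix $S$, take $c$ from Lemma~\ref{lem:cover}, and set
\begin{gather*}
B_0=n^n,\qquad B=n!\,B_0,\qquad q=2^{8B},\\
\Lambda=c+13,\qquad \sigma=(c+8)\Lambda,\qquad K=(c+1)\sigma,\qquad \tau_0=2^{n^2}K .
\end{gather*}
These constants do not depend on $S$. For finite $U\subset G$ and integers $i\ge1$, write
\[
\nu(U)=\frac{|U|}{|S|},\qquad S_g=S\cap g^{-1}S,\qquad Y_i=\{g:\nu(S_g)\ge q^{-i}\},
\]
and put $Y_0=\emptyset$. Then $Y_i=Y_i^{-1}$ and $\bigcup_iY_i=SS^{-1}$. Partition each $Y_i\setminus Y_{i-1}$ into at most $q^{ci}$ \emph{cells}, each contained in an abelian coset. Thus $Y_i$ is a union of at most $q^{(c+1)i}$ cells.

\paragraph{Clusters and types.}
A \emph{cluster of level $i$} is a set $P\subset G$ with $|P|=q^{Ki}$ such that the matrices $a^{-1}a'$, for distinct $a,a'\in P$, all have the same eigenspaces. Its \emph{type} is the set of projections onto these eigenspaces. These projections are nontrivial, because $G$ has trivial center. Two types \emph{commute} if all their projections commute. Pairwise commuting types are simultaneously diagonalizable, so there are at most $B_0$ of them.

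Any $q^{\tau_0i}$ elements of an abelian coset $gH$ include a cluster of level $i$. To see this, diagonalize $H$, with diagonal characters $\chi_1,\dots,\chi_n$. For each pair $s<t$ in turn, pass to a subset on which $gh\mapsto\chi_s(h)/\chi_t(h)$ is constant or injective. Each step can be made to retain at least the square root of the number of elements. If a cluster $P\subset gH$ has type $\fa$, then $P^{-1}$ is a cluster of type $g\fa g^{-1}$.

\paragraph{Regions.}
To a cluster of level $i$ we attach the set
\[
U(P)=\bigl\{t\in G:\ |\{a\in P:at\in S\}|\ge q^{-2i}|P|\bigr\}.
\]
Averaging over $P$ shows that, for $Z\subset S$,
\begin{align}
\nu(S_a\cap Z)\ge q^{-i}\ \text{ for all }a\in P
\quad\Longrightarrow\quad
\nu(U(P)\cap Z)\ge q^{-i}-q^{-2i}\ge q^{-2i}.
\label{eq:mass}
\end{align}
We call $P$ \emph{rich} if $P\subset Y_i$.

A \emph{region of type $\fa$ and level $j$} is a finite union of sets $U(P)$, where the clusters $P$ have type $\fa$ and level at least $j$, and at most $q^{(c+3)i}$ of them have level $i$, for each $i$. Since $gU(P)=U(Pg^{-1})$, left translation by $g$ preserves the level of a region and conjugates its type by $g$.

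\begin{lem}[Separation of types]
\label{lem:separation}
Let $j\ge1$.
\begin{enumerate}
\item[\textup{(i)}] If $U,V$ are regions of level $j$ whose types do not commute, then $\nu(U\cap V)\le q^{-9j}$.
\item[\textup{(ii)}] Let $V_1,\dots,V_M$ be regions of level $j$, with $M\ge q^{3j}$. If no type occurs more than $n!$ times, then $M^{-1}\sum_l\nu(V_l\cap S)\le q^{-2j}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an upper bound for the levels of all the clusters involved, and use downward induction on $j$. Above this bound the regions are empty.

We first check that (i) implies (ii) at the same level. By keeping the largest terms, we may assume that $M=q^{3j}$. A point in more than $B$ of the regions lies in two whose types do not commute. Such points have total measure at most $M^2q^{-9j}$. The average is therefore at most $B/M+M^2q^{-9j}\le q^{-2j}$.

We now prove (i), assuming both statements above level $j$. Let $P$ be a cluster of level $i\ge j$ and type $\fa$. Let $V'$ be a region of level $i$ whose type $\fb$ does not commute with $\fa$. We claim that
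\begin{align}
\nu(U(P)\cap V')\le4q^{-\Lambda i}.
\label{eq:single}
\end{align}

First consider a cluster $P'$ of $V'$ whose level is less than $\Lambda i$. An abelian coset contains $ab^{-1}$ for at most $|P|+|P'|$ pairs $(a,b)\in P\times P'$. Otherwise the bipartite graph of these pairs has an edge whose two ends have degree at least two. The coset then contains $ab^{-1}$, $a'b^{-1}$, and $ab'^{-1}$, with $a'\ne a$ and $b'\ne b$. It follows that $b(a^{-1}a')b^{-1}$ commutes with $b(b'^{-1}b)b^{-1}$, so $\fa$ commutes with $\fb$, a contradiction.

Since $\nu(a^{-1}S\cap b^{-1}S)=\nu(S_{ab^{-1}})$, and $Y_{\sigma i}$ is covered by $q^{c\sigma i}$ abelian cosets, we obtain
\[
q^{-4\Lambda i}\,\nu(U(P)\cap U(P'))
\le\frac1{|P||P'|}\sum_{a,b}\nu(S_{ab^{-1}})
\le q^{-\sigma i}+2q^{(c\sigma-K)i}=3q^{-\sigma i}.
\]
There are at most $q^{(c+3)\Lambda i}$ such clusters $P'$. Together they contribute at most $3q^{-\Lambda i}$ to~\eqref{eq:single}.

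The remaining clusters of $V'$ form a region $V''$ of level $\Lambda i>j$. Its translates $aV''$, for $a\in P$, have types $a\fb a^{-1}$. No type occurs more than $n!$ times among them. Otherwise two distinct elements $a,a'$ would conjugate each projection of $\fb$ in the same way, and $a^{-1}a'$ would commute with $\fb$. Since $|P|\ge q^{3\Lambda i}$, statement (ii) at level $\Lambda i$ gives
\[
q^{-2i}\,\nu(U(P)\cap V'')\le\frac1{|P|}\sum_{a\in P}\nu(S\cap aV'')\le q^{-2\Lambda i}.
\]
This proves~\eqref{eq:single}.

Each point of $U\cap V$ lies in $U(P)\cap U(P')$ for a cluster $P$ of $U$ and a cluster $P'$ of $V$. Group these pairs by their member of lower level and apply~\eqref{eq:single}. This gives
\[
\nu(U\cap V)\le2\sum_{i\ge j}q^{(c+3)i}\cdot4q^{-\Lambda i}\le16q^{-10j}\le q^{-9j}.\qedhere
\]
\end{proof}

\begin{lem}[Sampling]
\label{lem:sampling}
Let $\tau\ge\tau_0$ and $j\ge1$ be integers, let $Y\subset SS^{-1}$, and let $W\subset S$ satisfy $\nu(W)\ge q^{-2j}$. There are a nonempty set $T\subset W$, a set $E\subset G$, and a set $\mathcal B$ of types, with
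\[
|T|\le20(B_0+1)\tau,\qquad |E|,\,|\mathcal B|\le q^{8\tau j},
\]
such that the following hold.
\begin{enumerate}
\item[\textup{(i)}] Each $\fb\in\mathcal B$ is the type of a region $V$ of level $j$ with $\nu(V\cap W)\ge q^{-4j}$.
\item[\textup{(ii)}] If $g\in(\Pl(T)\cap Y)\setminus E$, then the cell of $g$ contains a rich cluster whose type lies in $\mathcal B$ and whose level $i$ satisfies $q^{\tau i}<|Y|$.
\end{enumerate}
\end{lem}

\begin{proof}
For each cell $C$, start from $Z_C=S$ and repeat the following step as long as possible. Find an $i\ge j$ for which more than $q^{\tau i}$ elements $g\in C\cap Y$ satisfy $\nu(S_g\cap Z_C)\ge q^{-i}$. Select a cluster $P$ of level $i$ among these elements, and remove $U(P)$ from $Z_C$.

Each selected cluster is rich, and its level satisfies $q^{\tau i}<|Y|$. By~\eqref{eq:mass}, the step removes measure at least $q^{-2i}$. Hence the process ends, and it selects at most $q^{2i}$ clusters of level $i$ in each cell of $Y_i$. This makes at most $q^{(c+3)i}$ in all.

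Let $V_\fb$ be the union of the sets $U(P)$ over all selected clusters of type $\fb$. It is a region of level $j$. For $g\in C\cap Y$, put $R_g=S_g\cap Z_C$, using the final value of $Z_C$. The types selected in one cell commute. Therefore
\begin{align}
S_g\ \text{ is covered by $R_g$ and at most $B_0$ sets $V_\fb$, with each $\fb$ selected in $C$.}
\label{eq:covered}
\end{align}

Consider the indexed family of all the sets $R_g\cap W$ and $V_\fb\cap W$. We claim that, for $i\ge j$, at most $q^{2\tau i}$ members have measure at least $q^{-i}$. By the stopping rule, at most $q^{(c+1+\tau)i}$ of the sets $R_g$ do. At most $q^{(c+3)i}$ types have a selected cluster of level less than $i$. For every other type, $V_\fb$ is a region of level $i$, and by Lemma~\ref{lem:separation}(ii) fewer than $q^{3i}$ of these satisfy $\nu(V_\fb\cap S)\ge q^{-i}$. Adding the three bounds proves the claim.

Call a member \emph{large} if its measure is at least $q^{-4j}$. Let $E$ and $\mathcal B$ be the sets of indices $g$ and $\fb$ of the large members. This gives (i) and the bounds on $|E|$ and $|\mathcal B|$.

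Put $s=20\tau$, and draw $(B_0+1)s$ points independently and uniformly from $W$. Consider a member with measure in $[q^{-i-1},q^{-i})$, where $i\ge4j$. It contains each point with probability at most $q^{2j-i}\le q^{-i/2}$. The probability that it contains at least $s$ of the draws is at most
\[
2^{(B_0+1)s}q^{-is/2}\le q^{-is/4}=q^{-5\tau i}.
\]
Since $\sum_{i\ge4}q^{2\tau(i+1)-5\tau i}<1$, there is an outcome in which only large members contain $s$ or more draws. Let $T$ be the set of points drawn.

If $g\in\Pl(T)\cap Y$, then $T\subset S_g$. One of the sets in~\eqref{eq:covered} therefore contains at least $s$ draws, and the corresponding member is large. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolate}]
Say that a unitary matrix $u$ is \emph{linked} to a type $\fa$ if $upu^*$ commutes with some member of $\fa$, for some nontrivial diagonal projection $p$. This is the vanishing at $u$ of the real polynomial
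\[
\prod_{p}\ \prod_{p'\in\fa}\|[upu^*,p']\|_F^2,
\]
whose degree is bounded in terms of $n$. Let $N=N(n)$ be the dimension of the space of polynomials of at most that degree. If no $u$ is linked to all the types in a family, then the same is true of some $N$ or fewer of them: take types whose polynomials form a basis of the span.

Let $J$ be the least integer such that no $u$ is linked to the types of all rich clusters of level at most $J$. Put $J=\infty$ if there is no such integer. There are only finitely many rich clusters. So in both cases there is a $u_0$ that is linked to the types of all rich clusters of level less than $J$.

\emph{Removing the levels from $J$ upward.}
Suppose that $J<\infty$. Choose at most $N$ rich clusters $P_l$, of types $\fa_l$ and levels $j_l\le J$, such that no $u$ is linked to every $\fa_l$. By~\eqref{eq:mass}, Lemma~\ref{lem:sampling} applies with
\[
\tau=\tau_0,\qquad j=j_l,\qquad Y=SS^{-1},\qquad W=S\cap U(P_l).
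\]
It gives $T_l$, $E_l$, and $\mathcal B_l$. Comparing its conclusion (i) with Lemma~\ref{lem:separation}(i) shows that every type in $\mathcal B_l$ commutes with $\fa_l$.

Put $Y^*=\bigcap_l\Pl(T_l)$, and suppose that some $g\in Y^*$ lies in none of the $E_l$. The cell of $g$ lies in an abelian coset $gH$. Choose $u$ so that $u^*Hu$ is diagonal. For each $l$, the cell contains a cluster whose type lies in $\mathcal B_l$. The projections of this type have the form $upu^*$, with $p$ diagonal, and they commute with $\fa_l$. Thus $u$ is linked to every $\fa_l$, a contradiction. It follows that
\begin{align}
|Y^*|\le Nq^{8\tau_0J}\le q^{\tau_1J},\qquad \tau_1:=8\tau_0+N.
\label{eq:survivors}
\end{align}
If $J=\infty$, we choose no sets $T_l$ and put $Y^*=SS^{-1}$.

\emph{Confining the levels below $J$.}
Apply Lemma~\ref{lem:sampling} once more, with $\tau=\tau_1$, $j=1$, $Y=Y^*$, and $W=S$. It gives $T_0$, $E_0$, and $\mathcal B_0$, whose sizes are bounded independently of $S$. Let $T$ be the union of $T_0$ and all the $T_l$. Its size is also bounded independently of $S$.

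Let $g\in\Pl(T)\setminus E_0$. The cell of $g$ contains a rich cluster $P$ of some type $\fb\in\mathcal B_0$, and by~\eqref{eq:survivors} its level is less than $J$. Then $P^{-1}$ is a rich cluster of the same level and of type $g\fb g^{-1}$. Hence $u_0$ is linked to $g\fb g^{-1}$. Consequently, $\Pl(T)$ lies in the zero set of
\[
x\longmapsto\prod_{g\in E_0}\|x-g\|_F^2\
\prod_{\fb\in\mathcal B_0}\ \prod_{p'\in\fb}\ \prod_p\bigl\|[xp'x^{\top},u_0pu_0^*]\bigr\|_F^2,
\]
where $p$ runs over the nontrivial diagonal projections. By Lemma~\ref{lem:noncommuting}, no factor vanishes identically on $G$. Neither does the product, since $G$ is a connected analytic manifold. Its degree is at most some $D$ that does not depend on $S$. Lemma~\ref{lem:subgroup}, applied to the polynomial functions of degree at most $D$ on $G$, completes the proof.
\end{proof}

\subsection{Frequency marching on a torus}
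\label{sec:march}

This is the only step in which the multiplicities must be rational. Galois conjugation supplies enough nonzero Fourier coefficients to propagate a phase through short relations~\cite{GM,Peb}.

\begin{proposition}[Frequency marching]
\label{prop:march}
A torus $G$ of dimension $r\ge1$ has $\kappa(G)\le3(r+2)$.
\end{proposition}

\begin{proof}
Write the free $G$-set as $G\times I$, and let $f,f'$ be nonzero multisets with equal moments up to order $3(r+2)$. Let $D\subset G$ be the set of first coordinates of both supports. It generates a group $\Z^s\times F$, where $F$ is finite and has $r$ generators.

For a large prime $p_0$, there is a homomorphism from this group to $A=\Z_{p_0}\times F$ that is injective on $DD^{-1}D$. The group $A$ also has $r$ generators. The moments of the pushforwards of $f$ and $f'$ are sums of moments of $f$ and $f'$, so they agree. A translation that matches the pushforwards is the image of some $h\in DD^{-1}$, and injectivity then gives $hf=f'$. We may therefore replace $G$ by $A$.

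Write characters additively, and let $\widehat f(\chi)=\bigl(\sum_af(a,i)\chi(a)\bigr)_{i\in I}$. If $\chi_1+\dots+\chi_j=0$, the moments of order $j$ determine $\widehat f(\chi_1)\otimes\dots\otimes\widehat f(\chi_j)$. By the case $j=2$, the transforms $\widehat f$ and $\widehat{f'}$ have the same support $\Sigma$, and $\widehat{f'}(\chi)=u(\chi)\widehat f(\chi)$ on $\Sigma$, with $|u(\chi)|=1$. For $j\le3(r+2)$ and $\chi_1,\dots,\chi_j\in\Sigma$, we obtain
\begin{align}
\chi_1+\dots+\chi_j=0\quad\Longrightarrow\quad u(\chi_1)\cdots u(\chi_j)=1.
\label{eq:phase}
\end{align}

Since $f$ has integer values, Galois conjugation shows that $\Sigma$ contains all generators of $\langle\chi\rangle$ whenever it contains $\chi$. Every element of a finite cyclic group is a sum of two or three generators. Indeed, modulo an odd prime power every residue is a sum of two units and also of three units. Modulo a power of two it is one or the other, according to its parity. The Chinese remainder theorem combines these representations.

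Let $\Sigma^+=\bigcup_{\chi\in\Sigma}\langle\chi\rangle$. Extend $u$ to $\Sigma^+$ by writing each element as a sum of at most three members of $\Sigma$ and multiplying their phases. By~\eqref{eq:phase}, this is well defined, and the extension satisfies~\eqref{eq:phase} on $\Sigma^+$ for $j\le r+2$. In particular, $u$ is a homomorphism on each $\langle\chi\rangle$.

Fix a prime $p$. The $p$-primary components of the members of $\Sigma$ lie in $\Sigma^+$ and generate a $p$-group of rank at most $r$. Some $r$ or fewer of these components, say $\psi_l$, already generate it. The relations of length at most $r$ show that
\[
\sum_lm_l\psi_l\longmapsto\prod_lu(m_l\psi_l)
\]
is a well-defined character of this group. The relations of length at most $r+1$ show that it agrees with $u$ on every $p$-primary component. Combining the primes, we see that $u|_\Sigma$ extends to a character of the dual group of $A$. Such a character is evaluation at some $a\in A$, and so $f'=af$.
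\end{proof}

\subsection{Backfill}
\label{sec:backfill}

We now attach one free argument to the isolating tuple. Once the tuple has been aligned, this argument reads off the multiplicity of any point.

\begin{proposition}[Backfill]
\label{prop:backfill}
Let $G$ act on $X$, and let $f$ be a multiset with support $S$. Suppose that $\emptyset\ne T\subset S$ has trivial pointwise stabilizer, and that $\Pl(T)$ lies in a subgroup $H$. Then the moments up to order $(|T|+1)\kappa(H)$ determine the orbit of $f$.
\end{proposition}

\begin{proof}
Put $\phi(g)=\prod_{t\in T}f(gt)$, which has finite support. Let $G$ act on $G\times(X\sqcup\{*\})$ by left multiplication on the first factor. On this free $G$-set, define the multiset
\[
F(g,*)=\phi(g),\qquad F(g,x)=\phi(g)f(gx).
\]
By~\eqref{eq:free}, each moment of $F$ of order $j$ is a moment of $f$ of order at most $(|T|+1)j$.

Let $f'$ have the same moments as $f$ up to the stated order, and define $\phi'$ and $F'$ from $f'$, using the same $T$. The first moment shows that $\phi'\ne0$. After translating $f'$, we may assume that $\phi'(1)>0$. For $h\notin H$,
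\[
\phi'(1)\phi'(h)\le\sum_g\phi'(g)\phi'(gh)=\sum_g\phi(g)\phi(gh)=0.
\]
Thus $F$ and $F'$ are both supported on $H\times(X\sqcup\{*\})$, where their $H$-moments coincide with their $G$-moments. Hence $F'=hF$ for some $h\in H$. Evaluating at $(h,*)$ and $(h,x)$ gives
\[
\phi'(h)=\phi(1)>0,\qquad \phi'(h)f'(hx)=\phi(1)f(x).
\]
Therefore $f'=hf$.
\end{proof}

\begin{lem}[Finite index]
\label{lem:index}
If $H$ has index $m$ in $G$, then $\kappa(G)\le2m\kappa(H)+1$.
\end{lem}

\begin{proof}
Write $G=\bigcup_{l=1}^mHg_l$. Let $f,f'$ lie in different $G$-orbits, with $f'(x)>0$ for some $x$. For each $l$, choose an $H$-moment $Q_l$ of order at most $\kappa(H)$ such that $Q_l(f')\ne c_l:=Q_l(g_lf)$. For a multiset $F$, put
\[
\Psi(F)=\sum_{g\in G}(gF)(x)\prod_{l=1}^m\bigl(Q_l(gF)-c_l\bigr)^2 .
\]
Then $\Psi(f)=0<\Psi(f')$. Expanding the product writes $\Psi$ as a fixed linear combination of $G$-moments of order at most $2m\kappa(H)+1$, of which only finitely many are nonzero for each $F$. One of these moments must separate $f$ from $f'$.
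\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first moment detects $f=0$, so assume that $f\ne0$.

(a) We use induction on $\dim G$. By Lemma~\ref{lem:index}, we may assume that $G$ is connected. The trivial group is immediate, and Proposition~\ref{prop:march} treats tori. Otherwise, choose $x_0$ with $f(x_0)>0$, and apply Proposition~\ref{prop:isolate} to $\{g:f(gx_0)>0\}$. Proposition~\ref{prop:backfill}, applied to $Tx_0$, gives
\[
\kappa(G)\le(k+1)\max_i\kappa(H_i).
\]
This is finite, because $\dim H_i<\dim G$.

(b) Let $S$ be the support of $f$. If labels are present, the geometric terms below refer to the underlying points.

In cases (i) and (ii), the moments up to order $d+1$ determine the dimension of the span of $S$, which is affine, totally geodesic, or linear as appropriate. If the span is proper, move the two multisets into the same subspace of that dimension. Tuples in this subspace are congruent exactly when they are congruent under its full isometry group, or its full orthogonal group in case (ii). Every such map extends to an element of $G$. We may therefore assume that $S$ spans the space. In case (ii), take $T$ to be a basis and $H=G$ in Proposition~\ref{prop:backfill}.

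In case (i), every finite set lies in a unique smallest closed ball. By Helly's theorem, applied in the Klein model for $\mathbb H^d$, some $d+1$ or fewer points of $S$ have the same smallest ball as $S$. Let $T$ consist of these points together with $d+1$ spanning points. If $gT\subset S$, uniqueness forces $g$ to fix the center of the ball. Hence $\Pl(T)$ lies in a copy of $\OO(d)$ or $\SO(d)$, and we apply (a) and Proposition~\ref{prop:backfill}.

In case (iii), the third moment detects whether $S$ has at least three points. If it does not, move both supports into $\{0,\infty\}$. The problem then reduces to the free action of $\Z_2$ on this pair. If it does, each triple of distinct points of $S$ spans an ideal triangle in $\mathbb H^3$, whose center depends equivariantly on the triple. At most four of these centers have the same smallest ball as all of them. The corresponding triples form a set $T$ of at most twelve points, whose placements lie in a copy of $\SO(3)$. We conclude as before.
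\end{proof}

\section{Consequences and examples}
\label{sec:consequences}

\subsection{Atomic environments and cryo-EM}

An atomic environment is a finite set $f$ of labeled points in $\R^3$. Its correlation of order $j$ is the measure $\int_{\OO(3)}(gf)^{\otimes j}\,dg$. The mass that this measure gives to an orbit is the moment~\eqref{eq:moments}. Theorem~\ref{thm:main} therefore answers the question in~\cite{Nigam}, for correlations taken at full resolution.

\begin{cor}[Completeness at a fixed order]
\label{cor:atoms}
There is an absolute constant $k$ such that the correlations up to order $k$ determine every atomic environment up to $\OO(3)$, for any number of atoms and species.
\end{cor}

The conclusion survives tomographic projection. View an unlabeled multiset in $\R^3$ as a measure, with Fourier transform $\widehat f$. As in~\cite{BBE}, its projected moments are
\[
PM_j(f)(\eta_1,\dots,\eta_j)=\E_{R\sim\mathrm{Haar}(\SO(3))}\prod_{i=1}^j\widehat f(R^{-1}\eta_i),
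\qquad\eta_i\in\R^2\times\{0\}.
\]

\begin{cor}[Cryo-EM without genericity]
With $k$ as in Corollary~\ref{cor:atoms}, the moments $PM_1(f),\dots,PM_k(f)$ determine every multiset $f$ in $\R^3$ up to $\OO(3)$. The same holds if the atoms are blurred by a known isotropic Gaussian.
\end{cor}

\begin{proof}
The blur multiplies $PM_j$ by a known nonzero function. For $\xi\in\R^j$ and $t\in\R$,
\[
PM_j(f)(t\xi_1e_1,\dots,t\xi_je_1)
=\sum_{x_1,\dots,x_j}f(x_1)\cdots f(x_j)\,\operatorname{sinc}\Bigl(t\Bigl\|\sum_i\xi_ix_i\Bigr\|\Bigr),
\]
where $\operatorname{sinc}y=(\sin y)/y$. Distinct $\OO(3)$-orbits of tuples give distinct quadratic forms $\|\sum_i\xi_ix_i\|^2$. Given two multisets, choose $\xi$ so that the finitely many forms that occur take distinct values. The functions $t\mapsto\operatorname{sinc}(at)$, for $a\ge0$, are linearly independent. Equal projected moments therefore give equal moments~\eqref{eq:moments}.
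\end{proof}

\subsection{Limits of the theorem}

\paragraph{Real weights.}
The theorem fails for arbitrary real weights, as is well known~\cite{GM}. Give vertex $x$ of a regular $N$-gon the weight $2+\cos(2\pi x/N+\theta)$. The moments of order less than $N$ do not depend on $\theta$, but the orbit does.

\paragraph{Dependence on the dimension.}
The order must grow with $d$, as it does for the group $\Z_2^d$~\cite{Peb}. For $d\ge2$, put $f_\pm(x)=d+2+\sum_ix_i\pm\prod_ix_i$ on $\{-1,1\}^d$. Under the group of sign changes, a moment can depend on the choice of sign only if it has at least $d+1$ factors. The same is then true under all isometries. The two multisets have different largest multiplicities, so $k\ge d+1$ for the isometry group of $\R^d$.

\section{Discussion and outlook}

In each of the classical geometries, the order of the moments needed to identify a finite configuration is bounded in terms of the dimension. For compact groups, the nonabelian part of the problem is resolved by the support alone, through isolating tuples. The values of the multiplicities matter only on tori.

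\paragraph{Future work.}
Our value of $k$ depends on the height gap and on a chain of subgroups, and we have not computed it. The optimal order in $\R^3$ remains open, as does its growth with $d$. The theorem also concerns exact moments at full resolution. In view of the examples in~\cite{DC}, a practical version would have to relate the resolution and the noise level to the number of points and their separation. Finally, the proof does not provide an efficient reconstruction algorithm.

\appendix
\section{Proof of the convolution bound}
\label{app}

The passage to a number field and the use of all its places follow~\cite{Bre,BB}. We also use an extremal subset in the manner of Petridis~\cite{Pet}, Dudley's chaining~\cite{Dud}, and Furstenberg's observation that a measure preserved by strongly contracting maps must charge subspaces~\cite{Fur}. Notation in this appendix is local to it.

For $\mu\ge0$, we have $\|\lambda(\mu)\|^2=\lim_s\bigl((\check\mu*\mu)^{*s}(1)\bigr)^{1/s}$, where $\check\mu(g)=\mu(g^{-1})$. Hence the norm does not depend on the ambient group, and it can only increase under a homomorphism. We quote three results.

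\begin{enumerate}
\item[(H)] \emph{Height gap}~\cite{Bre}. Let $\mathbb K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the standard absolute value on $\mathbb Q_v$, and put $n_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. For finite $F\subset\mathrm{GL}_n(\mathbb K)$, let
\[
R_v(F)=\lim_s\max_{b\in F^s}\|b\|^{1/s}=\inf_s\max_{b\in F^s}\|b\|^{1/s},
\]
computed in any operator norm at $v$. There is $h_n>0$, depending only on $n$, such that $\sum_vn_v\log^+R_v(F)\ge h_n$ unless $F$ generates a virtually solvable group.
\item[(M)] \emph{Mal'cev--Platonov theorem}; see~\cite{BGT}. A virtually solvable subgroup of $\mathrm{GL}_n(\C)$ has a triangularizable subgroup of index at most $J_n$, where $J_n$ depends only on $n$.
\item[(D)] \emph{Covering numbers}~\cite{Dud}. For a class of sets of finite VC dimension there is a $D$, depending only on that dimension, with the following property. For every probability measure $\nu$ and every $i\ge1$, the class has a $2^{-i}$-net of size at most $2^{Di}$ for the distance $\nu(U\triangle U')$.
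\end{enumerate}

\begin{lem}[Sets in general position]
\label{lem:general}
Let $n\ge3$ and $m=n^2$. There are $\gamma,C>0$ such that $\|\lambda(1_A)\|\le C|A|^{1-\gamma}$ for every finite $A\subset\SO(n)$ in which any $m$ distinct elements are linearly independent.
\end{lem}

\begin{proof}
We will choose a large integer $\omega_0$, then a small $\gamma$, and then a large $C$, all depending only on $n$. Suppose that $A_0$ violates the bound. Let $\Delta(a_1,\dots,a_m)$ be the determinant of $m$ matrices, viewed as vectors.

The entries of the matrices in $A_0$ and the inverses of the nonzero values of $\Delta$ generate a finitely generated $\mathbb Q$-algebra. By the Nullstellensatz, it maps to $\overline{\mathbb Q}$. We may therefore assume that $A_0\subset\SO_n(\mathbb K)$ for a number field $\mathbb K$.

\medskip\noindent\emph{Step 1: An almost independent coupling.}
For $B\subset A_0$, let $T_B$ be the compression of $\lambda(1_B)$ to a fixed finite subset of the group, chosen so large that $\|T_{A_0}\|>C|A_0|^{1-\gamma}$. Choose a nonempty $A\subset A_0$ that maximizes $\|T_A\|/|A|^{1-\gamma}$, and let $\mu$ be uniform on $A$. Then $|A|^\gamma>C$, and
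\[
\|T_B\|\le\mu(B)^{1-\gamma}\|T_A\|\qquad(B\subset A).
\]
Let $\phi,\phi'\ge0$ be unit vectors with $T_A\phi=\|T_A\|\phi'$ and $T_A^*\phi'=\|T_A\|\phi$. Draw a pair $(a,t)$, with $a\in A$, with probability $\phi(t)\phi'(at)/\|T_A\|$. Then $t$ has law $\phi^2$ and $at$ has law $\phi'^2$. Put $z=te_1$ and $z'=az$, and let $\nu,\nu'$ be the laws of these nonzero vectors. For $B\subset A$ and any set $U$ of vectors,
\begin{gather}
\PP(a\in B,\ z\in U)\le\mu(B)^{1-\gamma}\nu(U)^{1/2},
\qquad \PP(a\in B)\ge(1-\gamma)\mu(B),
\label{eq:box}\\
|\PP(a\in B,\ z\in U)-\mu(B)\nu(U)|\le2\sqrt\gamma.
\label{eq:indep}
\end{gather}
To see this, put $b=\mu(B)$ and $\psi=T_B^*\phi'/\|T_A\|$. The joint probability equals $\langle\psi,\phi\,1_{te_1\in U}\rangle$, and $\|\psi\|\le b^{1-\gamma}$. This gives the first bound, and applying it to $A\setminus B$ gives the second. The third follows from
\[
\|\psi-b\phi\|^2\le b^{2-2\gamma}-2(1-\gamma)b^2+b^2\le4\gamma.
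\]
The same bounds hold for $z'$ and $\nu'$.

\medskip\noindent\emph{Step 2: Cones.}
Fix a place $v$. We work over $\C$ if $v$ is Archimedean, and over $\mathbb K_v$ otherwise. A \emph{cone} is a set $\{x:|l_1(x)|\le\alpha|l_2(x)|\}$, where $l_1,l_2$ are linear forms and $\alpha\ge0$. Invertible linear maps preserve the class of cones.

The VC dimension of this class is bounded in terms of $n$ alone. Over $\C$, a cone is defined by the sign of a Hermitian form. At a finite place, the trace of a cone on a finite set can be defined with $\alpha=1$, after rescaling $l_2$. Algebraically closed valued fields are NIP~\cite[Appendix~A]{Sim}, so by the compactness theorem the formula $|l_1(x)|\le|l_2(x)|$ has bounded VC dimension over all valued fields.

Let $(U_a)_{a\in A}$ be cones, and let $U_a^i$ be a nearest member of the net in (D). The pair $(U_a^i,U_a^{i+1})$ takes at most $2^{3Di}$ values. Partition $B$ according to this value, and apply~\eqref{eq:box} and concavity. Since $\nu$ has finite support, $\nu(U_a\triangle U_a^i)=0$ for large $i$. For $\gamma\le1/(12D)$ and $j\ge1$, we obtain
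\begin{align}
\PP(a\in B,\ z\in U_a\triangle U_a^j)
\le\mu(B)^{1-\gamma}\sum_{i\ge j}2^{3Di\gamma}\,2^{(1-i)/2}
\le9\mu(B)^{1-\gamma}2^{-j/4}.
\label{eq:chain}
\end{align}
If $\nu(U_a)\le2^{-j}$ for all $a\in B$, we may start the chain from $U_a^j=\emptyset$. Therefore
\begin{align}
\nu(U_a)\le\eta\ \text{ for all }a\in B
\quad\Longrightarrow\quad
\PP(a\in B,\ z\in U_a)\le11\mu(B)^{1-\gamma}\eta^{1/4}.
\label{eq:small}
\end{align}
Combining~\eqref{eq:indep} with~\eqref{eq:chain} also gives
\[
|\PP(z\in U_a)-\E_{a\sim\mu}\nu(U_a)|\le10\cdot2^{-j/4}+2^{Dj+1}\sqrt\gamma .
\]
With a suitable $j$, the right side tends to zero with $\gamma$. These estimates hold for $z'$ and $\nu'$ too.

The events $z\in U_a$ and $z'\in aU_a$ coincide, so $\E_{a\sim\mu}[\nu(U_a)-\nu'(aU_a)]$ tends to zero with $\gamma$, uniformly. Choose each $U_a$ first to maximize this difference and then to minimize it. The maximum is nonnegative and the minimum is nonpositive, since the whole space is a cone. By Markov's inequality, there is a set $A_v\subset A$ with
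\begin{align}
\mu(A_v)\ge1-\delta,\qquad |\nu(U)-\nu'(aU)|\le\delta
\quad\text{for all $a\in A_v$ and all cones $U$.}
\label{eq:invariant}
\end{align}
Here $\delta$ depends only on $n$ and $\gamma$, and tends to zero with $\gamma$. We take $\delta\le1/(16\omega_0^2)$.

\medskip\noindent\emph{Step 3: A thin cone of large measure.}
Let $N,N'$ be norms, ultrametric if $v$ is finite. Measure $a$ as an operator from $N$ to $N'$, and $a^{-1}$ in the opposite direction. Put
\[
\ell(a)=\log\bigl(\|a\|\,\|a^{-1}\|\bigr),\qquad
\rho=\max_{r\ge0}\ r\,\mu\{\ell\ge r\}^{1/2},\qquad
\rho_v=\inf_{N,N'}\rho .
\]
Then $\E_\mu\ell\le2\rho$, and $\rho_v=0$ for all but finitely many $v$.

Call a cone \emph{$r$-thin} for a norm if it has the form
\[
\bigl\{x:\ |l_1(x)|/\|l_1\|\le e^{-r}\,|l_2(x)|/\|l_2\|\bigr\}.
\]
If $\ell(a)\ge2r$, there are $r$-thin cones $U$ for $N$ and $U'$ for $N'$ such that $U\cup a^{-1}U'$ is the whole space. Indeed, choose nonzero forms with $\|l'a\|=\|l'\|\|a\|$ and $\|la^{-1}\|=\|l\|\|a^{-1}\|$. Use the pair $(l'a,l)$ for $U$ and the pair $(la^{-1},l')$ for $U'$. If $x\notin U$ and $ax\notin U'$, multiplying the two strict inequalities gives $\ell(a)<2r$.

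Suppose that $\rho_v>0$. We claim that there are norms $N,N'$ and a number $\omega\in[\omega_0,|A|^{1/2}]$ such that
\begin{align}
\text{some $(\omega\rho/2)$-thin cone has measure }\ \eta\ge44^{-4}\omega^{-8\gamma},
\label{eq:thin}
\end{align}
either for $N$ and $\nu$, or for $N'$ and $\nu'$. Put $F=A_v^{-1}A_v$.

First suppose that $\log R_v(F)<\sigma<\rho_v/2$ for some $\sigma$. Fix a norm $N_0$ and an element $a_0\in A_v$, and put
\[
N(x)=\sup_{s\ge0,\ b\in F^s}e^{-s\sigma}N_0(bx),\qquad N'(x)=N(a_0^{-1}x).
\]
Then $\ell\le2\sigma<\rho$ on $A_v$. Let $r$ attain the maximum that defines $\rho$. Put $B=\{\ell\ge r\}$ and $\omega=\mu(B)^{-1/2}$, so that $r=\omega\rho\ge\rho$. The set $B$ is nonempty and disjoint from $A_v$, so $\omega_0\le\omega\le|A|^{1/2}$. Each $a\in B$ has a pair of $(r/2)$-thin cones as above. If $\eta$ is the largest of their measures, then~\eqref{eq:box} and~\eqref{eq:small} give
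\[
\tfrac12\mu(B)\le\PP(a\in B)\le22\mu(B)^{1-\gamma}\eta^{1/4}.
\]
This proves~\eqref{eq:thin}.

Otherwise $\log R_v(F)\ge\rho_v/2$. Choose norms with $\rho\le2\rho_v$. Some $b\in F^{4\omega_0}$ has norm at least $e^{\omega_0\rho}$ from $N$ to $N$. Also $\|b^{-1}\|\ge1$, because $\det b=1$. Hence $U\cup b^{-1}U'$ is the whole space for two cones that are $(\omega_0\rho/2)$-thin for $N$. Applying~\eqref{eq:invariant} to the $8\omega_0$ letters of $b$ gives $\nu(b^{-1}U')\le\nu(U')+1/2$. One of the two cones therefore has measure at least $1/4$, and~\eqref{eq:thin} holds with $\omega=\omega_0$.

\medskip\noindent\emph{Step 4: The determinant is small.}
Since $a^{-1}=a^\top$, inverting all its arguments changes $\Delta$ at most by a sign. By symmetry, we may assume that the cone $U$ in~\eqref{eq:thin} is thin for $N'$ and has $\nu'(U)=\eta$. Thus $\PP(z\in a^{-1}U)=\eta$.

Let $B_1=\{a:\nu(a^{-1}U)\ge(\eta/22)^4\}$. By~\eqref{eq:small} we have $\PP(a\in B_1)\ge\eta/2$, so $\mu(B_1)\ge\eta^2/4$ by~\eqref{eq:box}. Averaging with respect to $\nu$ gives a vector $x\ne0$ for which $B_2=\{a:ax\in U\}$ satisfies
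\[
\mu(B_2)\ge(\eta/22)^4\eta^2/4\ge c_1\omega^{-48\gamma},
\]
where $c_1>0$ is absolute.

Choose a basis $x_1=x,x_2,\dots,x_n$ with $N(\sum_jc_jx_j)\asymp\max_j|c_j|N(x_j)$. Choose a basis $x_1',\dots,x_n'$ with the same property for $N'$, whose first coordinate is the form $l_1$ that defines $U$. At a finite place, such bases exist with implied constants equal to one~\cite[Chapter~II, \S1]{Weil}. Over $\C$, John's theorem and orthogonalization give constants that depend only on $n$. The same convention applies to $\lesssim$ below.

In these bases, the entries of $a$ satisfy $|a_{ij}|\lesssim\|a\|N(x_j)/N'(x_i')$. For $a\in B_2$, the bound on $a_{11}$ improves by the factor $e^{-\omega\rho/2}$. The matrices of all $a\in A$ have the same determinant $\zeta$ in these bases, and the change of bases multiplies $\Delta$ by $\zeta^n$. Put $w=\prod_jN(x_j)/\prod_iN'(x_i')$. Expanding $\Delta$ and the determinant of $a^{-1}$ gives
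\[
|\zeta|^n\,|\Delta(a_1,\dots,a_m)|\lesssim w^n\prod_i\|a_i\|,
\qquad w/|\zeta|\lesssim\|a^{-1}\|^n.
\]
The first bound gains the factor $e^{-\omega\rho/2}$ when every $a_i$ lies in $B_2$. Hence
\begin{align}
\log|\Delta(a_1,\dots,a_m)|_v
\le C_n1_{v\mid\infty}+\sum_i\ell(a_i)-\frac{\omega\rho}2\,1_{a_1,\dots,a_m\in B_2}.
\label{eq:det}
\end{align}

Average this over uniformly random $m$-tuples of distinct elements of $A$. Take $\gamma\le1/(96m)$. For large $C$ we have $|B_2|\ge c_1|A|^{1-24\gamma}\ge2m$, so the last event has probability at least $(\mu(B_2)/2)^m\ge(c_1/2)^m\omega^{-1/2}$. Put
\[
L=\tfrac12(c_1/2)^m\omega_0^{1/2}-2m,
\]
which is positive for large $\omega_0$. We obtain
\begin{align}
\E\log|\Delta|_v\le C_n1_{v\mid\infty}-L\rho_v.
\label{eq:local}
\end{align}
This also holds if $\rho_v=0$, because~\eqref{eq:det} without its last term is valid for all norms.

\medskip\noindent\emph{Step 5: Summing over the places.}
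The determinant is nonzero on every tuple in the average. The product formula and~\eqref{eq:local} therefore give $\sum_vn_v\rho_v\le C_n/L$.

On the other hand, let $M=mJ_n$, take distinct $a_1,\dots,a_M\in A$, and put $F'=\{a_1^{-1}a_i:1\le i\le M\}$. If $F'$ generated a virtually solvable group, then by (M) some $m$ of the $a_i$ would lie in one coset of a triangularizable group. They would then be linearly dependent. Thus (H) applies to $F'$. For any norms at $v$, we have $\log\|a_1^{-1}a_i\|\le\ell(a_1)+\ell(a_i)$, because $\|a_i^{-1}a_1\|\ge1$. Hence $\log^+R_v(F')\le\sum_i\ell(a_i)$. Average over the tuples, and then optimize the norms at each place. This gives
\[
h_n\le2M\sum_vn_v\rho_v\le2MC_n/L,
\]
which is false for large $\omega_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
We use induction on $\dim G$. The constants $C$ and $\varepsilon\le1$ may change from line to line. By splitting $\mu$ among the components of $G$, we may assume that $G$ is connected. The abelian case is immediate, so let $\pi(G)\subset\SO(n)$ be an adjoint quotient, and put $m=n^2$.

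Let $G$ act on $M_n(\R)$ by left multiplication through $\pi$. Let $\mathcal H$ consist of the stabilizers of the subspaces that are not invariant. These subgroups have smaller dimension and form finitely many conjugacy classes. Write $\beta'(\mu)$ for the largest mass of a coset of a member of $\mathcal H$. Then $\beta'(\check\mu)=\beta'(\mu)$. For $e<m$, let $b_e(\mu)$ be the largest value of $\mu(\pi^{-1}W)$ over subspaces $W$ of dimension at most $e$.

Suppose first that $\mu$ is a probability measure, and draw $M\ge m$ independent samples from $\pi_*\mu$. The probability that some $m$ of them are linearly dependent is at most $mM^mb_{m-1}(\mu)$. By convexity of the norm and Lemma~\ref{lem:general},
\[
\|\lambda(\mu)\|\le CM^{-\gamma}+mM^mb_{m-1}(\mu).
\]
Optimizing $M$ gives $\|\lambda(\mu)\|\le Cb_{m-1}(\mu)^\varepsilon$.

A proper invariant subspace does not meet $\pi(G)$, because $\pi(G)$ spans $M_n(\R)$. For any other proper subspace $W$ and probability measures $\mu_1,\mu_2$, the Cauchy--Schwarz inequality gives
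\[
(\mu_1*\mu_2)(\pi^{-1}W)^2
\le\sum_{g,g'}\mu_1(g)\mu_1(g')\,\mu_2\bigl(\pi^{-1}(g^{-1}W\cap g'^{-1}W)\bigr).
\]
Separating the terms with $g^{-1}W=g'^{-1}W$ yields
\[
b_e(\mu_1*\mu_2)^2\le\beta'(\mu_1)+b_{e-1}(\mu_2).
\]
Since $b_0=0$, induction on $e$ shows that $b_{m-1}((\check\mu*\mu)^{*m})\le2\beta'(\mu)^{2^{-m}}$. The operator norm of this convolution is $\|\lambda(\mu)\|^{2m}$. Therefore $\|\lambda(\mu)\|\le C\beta'(\mu)^\varepsilon$. By scaling, this holds for every measure of mass at most one.

Finally, fix $\delta>0$. Remove from $\mu$, one at a time, its restrictions to cosets of members of $\mathcal H$ that still have mass at least $\delta$. At most $1/\delta$ pieces are removed. By induction, each has operator norm at most $C\beta^\varepsilon$. The remainder has norm at most $C\delta^\varepsilon$. Taking $\delta=\beta^{\varepsilon/2}$ completes the proof.
\end{proof}

\end{document}
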